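\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\bm{1}}
\newcommand{\la}{\lessapprox}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\OP}{\mathcal{O}_{\mathbf{P}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\RSS}{RSS}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\renewcommand{\theassumption}{\Alph{assumption}}

\begin{document}

\title[Likelihood ratio intervals for multiple isotonic regression]{Likelihood ratio confidence intervals for multiple isotonic regression}
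\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{likelihood ratio, confidence interval, multiple isotonic regression, Gaussian isoperimetry, shape constraints}

\begin{abstract}
We study likelihood ratio inference for the value $f_0(x_0)$ of a coordinatewise nondecreasing regression function of $d\ge2$ variables. For $d=1$ this is the method of Banerjee and Wellner. Deng, Han and Zhang asked whether it extends to several variables. Lacking a local theory of the least squares estimator, they built their intervals from block estimators instead.

We show that the likelihood method works in every dimension. Suppose that the design is uniform, the errors are Gaussian, and $f_0$ has positive partial derivatives and a quadratic Taylor remainder at $x_0$. Then
\[
\limsup_{n\to\infty}\Prob\big(2\log\lambda_n(f_0(x_0))>t\big)\le \Prob(\chi_1^2>t),\qquad t>0 .
\]
The likelihood ratio interval with the textbook critical value is therefore asymptotically valid, and needs no tuning and no simulation. Its length is $\OP(n^{-1/(d+2)})$, the order of the block intervals. For every $d\ge3$ it is shorter than these by a power of $n$.
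\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A main attraction of shape constraints is that they permit inference without tuning parameters. Three lines of work lead to the problem treated here.
\begin{itemize}
\item (\emph{Likelihood ratios in one dimension}) The likelihood ratio statistic for the value of a univariate monotone function has a limit law free of nuisance parameters \cite{BW01,Ban07}. See \cite{GS18} for a survey and \cite{Dos19} for concave regression.
\item (\emph{Least squares in several dimensions}) Global risk bounds for the isotonic least squares estimator (LSE) are given in \cite{CGS18,HWCS19,Han21}. Likelihood ratio tests of global hypotheses under convex constraints are studied in \cite{HSS22}. These results do not control the fit at a given point.
\item (\emph{Inference in several dimensions}) Pointwise limit laws are known for the block max-min estimators \cite{FLN20,DZ20,HZ20}. Deng, Han and Zhang \cite{DHZ21} turned them into confidence intervals (CIs), and \cite{WG23} gave a Bayesian counterpart. Honest CIs over monotone H\"older classes are constructed in \cite{KK20}, and additive models are treated in \cite{Ren26}.
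\end{itemize}

We observe
\begin{equation}\label{model}
Y_i=f_0(X_i)+\xi_i,\qquad i=1,\dots,n,
\end{equation}
where the errors have variance $\sigma^2$ and $f_0$ lies in the class $\mathcal F_d$ of coordinatewise nondecreasing functions on $[0,1]^d$. With $\RSS(f)=\sum_i(Y_i-f(X_i))^2$, the Gaussian likelihood ratio statistic for the hypothesis $f_0(x_0)=m$ is
\[
2\log\lambda_n(m)=\sigma^{-2}\Big\{\min_{f\in\mathcal F_d,\ f(x_0)=m}\RSS(f)-\min_{f\in\mathcal F_d}\RSS(f)\Big\}.
\]
The introduction of \cite{DHZ21} asks whether this statistic can be used when $d\ge2$, and gives two reasons for doubt. No local limit theory for the LSE was available, and the LSE adapts worse than the block estimators to constant signals. To our knowledge, it has not been shown for any $d\ge2$ that $2\log\lambda_n(f_0(x_0))$ is even bounded in probability.

We answer the question in the affirmative, for uniform random design and Gaussian errors. At a smooth point the statistic is asymptotically dominated by $\chi^2_1$ in every dimension (Theorem \ref{thm:chi}). Inverting the test gives a valid CI of length $\OP(n^{-1/(d+2)})$ (Theorem \ref{thm:CI}). For $d\ge3$, where the doubts about the LSE were strongest, this CI is polynomially shorter than that of \cite{DHZ21} (Theorem \ref{thm:short}).

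The proof does not pass through a limit law. The square root of either one-sided statistic is a $1$-Lipschitz function of the standardized errors. If it vanished with probability $1/2$ given the design, the Gaussian isoperimetric inequality \cite{Bor75} would give the bound. Two things stand in the way: the design is random, and the curvature of $f_0$ and the boundary of the cube bias the LSE.

For the first, we note that deleting an observation has the same effect as moving its response close to $m$. This gives a Poincar\'e inequality for design and errors jointly, with asymptotically the Gaussian constant. Bobkov's tensorization argument \cite{Bob97,BM00} then gives isoperimetry.

For the second, we compare $f_0$ with the geometric mean $(x_1\cdots x_d)^{1/d}$. Volume preserving rescalings of the axes allow many different points of this one model to serve as a barrier at $x_0$. It is then enough to bound an \emph{average} bias, which the optimality conditions of the LSE do directly. The same invariance underlies Hammersley's work on increasing subsequences \cite{Ham72,AD95}.

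The gain in length has a different source. For $d\ge3$ the noise acts on the level surfaces of the fit like a surface tension, so that changing the fit at one point changes it over a wide region. We quantify this with subadditive cell problems and convex duality, in the spirit of stochastic homogenization \cite{DMM86,AS16}.

Section \ref{sec:main} states the results and compares them with \cite{DHZ21}. The proofs are in the appendices.

\subsection{Notation}

Vectors are ordered coordinatewise, and \emph{monotone} means nondecreasing in this order. We write $\one=(1,\dots,1)$, $e_k$ for the $k$th unit vector, $[y,z]=\{x:y\le x\le z\}$ and $O_y=\{x:x\ge y\}$. A set $U\subset\R^d$ is an \emph{upper set} if $O_y\subset U$ for all $y\in U$. Boxes have sides parallel to the axes, and $|B|$ is the volume of $B$. We put $a_\pm=\max(\pm a,0)$. The standard normal density and distribution function are $\varphi$ and $\Phi$. The constants $c,C>0$ may change from line to line, and $a\lesssim b$ means $a\le Cb$.

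\section{Confidence interval: The likelihood ratio approach}\label{sec:main}

\subsection{The theory in \cite{BW01,DHZ21}: a review}

Let $d=1$ and $f_0'(x_0)>0$. Then $2\log\lambda_n(f_0(x_0))$ converges weakly to a universal law \cite{BW01,Ban07}. The proof represents both fits as slopes of convex minorants, a tool that is not available for $d\ge2$.

For general $d$, the CI of \cite{DHZ21} is centred at the average of the block max-min and min-max estimators. Its half-length is $c_\delta\hat\sigma/\sqrt{n_{\hat u,\hat v}}$, where $n_{\hat u,\hat v}$ counts the design points in a block selected by these estimators. If all partial derivatives at $x_0$ are positive, its coverage is asymptotically exact, and $n^{1/(d+2)}$ times its length has a positive, finite weak limit. The constant $c_\delta$ depends on $d$ and was simulated for $d\le3$.

\subsection{A chi-square bound for the likelihood ratio}

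Fix $d\ge2$, $x_0\in(0,1)^d$ and $K\ge1$.

\begin{assumption}\label{A}
$f_0\in\mathcal F_d$, and for some $g\in[1/K,K]^d$,
\[
|f_0(x)-f_0(x_0)-g\cdot(x-x_0)|\le K|x-x_0|^2\qquad\text{when } |x-x_0|\le 1/K .
\]
We denote the class of such functions by $\mathcal F_d(x_0,K)$.
\end{assumption}

\begin{assumption}\label{B}
The $X_i$ are i.i.d.\ uniform on $[0,1]^d$. The $\xi_i$ are i.i.d.\ $\mathcal N(0,\sigma^2)$ and independent of the design.
\end{assumption}

Assumption \ref{A} holds for some $K$ if $f_0\in\mathcal F_d$ is $C^2$ near $x_0$ with positive partial derivatives. Elsewhere $f_0$ may have jumps and flat regions. Assumption \ref{B} is the setting in which \cite{DHZ21} discuss the univariate test.

\begin{theorem}\label{thm:chi}
Under Assumption \ref{B}, for every $t>0$,
\[
\limsup_{n\to\infty}\ \sup_{f_0\in\mathcal F_d(x_0,K)}\Prob_{f_0}\big(2\log\lambda_n(f_0(x_0))>t\big)\le\Prob(\chi^2_1>t).
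\]
\end{theorem}

\subsection{Confidence interval}

Let $\hat\sigma^2\to_p\sigma^2$. One may take $\hat\sigma^2=n^{-1}\min_{f\in\mathcal F_d}\RSS(f)$, which is consistent by the risk bounds of \cite{HWCS19}. With $\chi^2_{1,1-\delta}$ the $(1-\delta)$-quantile of $\chi_1^2$, define
\begin{equation}\label{CI}
\mathcal I_n=\big\{m:\ (\sigma^2/\hat\sigma^2)\cdot2\log\lambda_n(m)\le\chi^2_{1,1-\delta}\big\}.
\end{equation}
The statistic is convex in $m$, so $\mathcal I_n$ is an interval. Its endpoints can be found by bisection, with one constrained isotonic regression per step.

\begin{theorem}\label{thm:CI}
Under Assumptions \ref{A} and \ref{B},
\[
\liminf_{n\to\infty}\Prob\big(f_0(x_0)\in\mathcal I_n\big)\ge1-\delta,\qquad
\sup_{m\in\mathcal I_n}|m-f_0(x_0)|=\OP\big(n^{-1/(d+2)}\big).
\]
\end{theorem}

\begin{theorem}\label{thm:short}
If moreover $d\ge3$, then
\[
\sup_{m\in\mathcal I_n}|m-f_0(x_0)|=\OP\Big(n^{-\frac1{d+2}-\frac{1}{50d(d+2)}}\Big).
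\]
\end{theorem}

Since $\mathcal I_n$ contains the LSE at $x_0$, both bounds also apply to the error of that estimator.

\medskip\noindent\textbf{Non-uniform random design.} The statistic is unchanged by increasing transformations of the individual covariates. The three theorems therefore extend to independent covariates whose densities are positive and Lipschitz near the coordinates of $x_0$.

\subsection{Comparison with the approach of \cite{DHZ21}}

The CI \eqref{CI} uses the same critical value, $3.84$ at level $95\%$, in every dimension. For $d\ge3$, its length divided by that of the block CI tends to zero at a polynomial rate. The block CI keeps three advantages: it needs only differentiability at $x_0$, it allows non-Gaussian errors, and its coverage is asymptotically exact.

\begin{remark}
Theorem \ref{thm:short} is compatible with the local minimax rate $n^{-1/(d+2)}$ of \cite{HZ20}. That rate refers to monotone perturbations of $f_0$ which leave $\mathcal F_d(x_0,K)$. The CI \eqref{CI} exploits smoothness without being told about it, and for $d\ge3$ it cannot be uniformly valid over all of $\mathcal F_d$.
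\end{remark}

\begin{remark}
We do not identify a limit law for the statistic, and the bound of Theorem \ref{thm:chi} may be conservative. We have not optimized the exponent in Theorem \ref{thm:short} and do not expect it to be sharp.
\end{remark}

\appendix

\section{Proofs of Theorems \ref{thm:chi} and \ref{thm:CI}}

\subsection{Rescaled models}

We use units in which the design has intensity one. Throughout, $\epsilon\to0$ and
\[
L=\log(1/\epsilon),\qquad A=\epsilon^{-2/(d+2)},\qquad \ell(z)=z_1+\dots+z_d .
\]
We write $a\la b$ for $a\le CL^Cb$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\epsilon^p)$ for every $p$. When taking expectations we discard such complements without comment. The variables concerned have second moments polynomial in $1/\epsilon$.

A \emph{model} consists of a box $D$ with sides at most $\epsilon^{-C}$, a monotone signal $h$ on $D$, and $N\ge|D|$ independent trials. With probability $|D|/N$ a trial yields a uniform point $X_i\in D$ with an independent mark $\xi_i\sim\mathcal N(0,1)$. Otherwise it is empty. The responses are $Y_i=\epsilon h(X_i)+\xi_i$.

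The design is within total variation distance $|D|/N$ of a unit Poisson process \cite{BH84}. Our bounds are uniform in $N$, so they also hold for Poisson designs. Restriction to a sub-box gives a model with the same $N$. So does a \emph{diagonal map} $z\mapsto(b_kz_k+c_k)_k$ with $b_k>0$ and $\prod_kb_k=1$, since it preserves order and volume.

Put $\ip{v}{w}=\sum_iv(X_i)w(X_i)$, with norm $\|\cdot\|$, and $\RSS(\Psi)=\|Y-\epsilon\Psi\|^2$. For monotone $\Psi$ let
\[
\dev(\Psi)=\RSS(\Psi)-\min\RSS,\qquad \Lambda_z(m)=\min\{\dev(\Psi):\Psi(z)=m\},
\]
where the minima are over monotone functions. Let $F_i$ be the fitted values, and set
\[
F_-(z)=\max_{X_i\le z}F_i,\qquad F_+(z)=\min_{X_i\ge z}F_i,\qquad F=(F_-+F_+)/2 .
\]
An empty maximum (minimum) is read as the smallest (largest) fitted value, and as $0$ if there are no points. The residual $\rho=Y-\epsilon F$ satisfies $\ip\rho\Psi\le0$ for monotone $\Psi$, and $\ip{\rho}{\psi(F)}=0$ for every function $\psi$ \cite[Section 1.3]{RWD88}. Hence
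\begin{equation}\label{dev}
\dev(\Psi)=\epsilon^2\|\Psi-F\|^2+2\epsilon|\ip\rho\Psi| .
\end{equation}

A model is \emph{regular at} $(z,m)$ if there are $a\in[1/C,C]^d$ and $S$ with $1/\epsilon\la S\le1/\epsilon$ such that $z+[-S,S]^d\subset D$ and
\begin{equation}\label{reg}
|h(z+x)-m-a\cdot x|\le C(1+|x|^2/S),\qquad x\in[-S,S]^d .
\end{equation}
It is \emph{normalized} if $z=0$, $m=0$ and $a=\one$. Any regular model can be normalized by a diagonal map, a shift of the responses, and a change of $\epsilon$ and $S$ by bounded factors. The reflection $(z,Y)\mapsto(-z,-Y)$ preserves the class of normalized models.

In \eqref{model} we may assume $\sigma=1$. Put
\[
\epsilon=\Big(\frac{g_1\cdots g_d}{n}\Big)^{1/d},\qquad z_k=\frac{g_k(x-x_0)_k}{\epsilon},\qquad h(z)=\frac{f_0(x)-f_0(x_0)}{\epsilon}.
\]
This gives a normalized model with $N=n$ and $S\asymp1/\epsilon$, in which
\begin{equation}\label{resc}
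|h(z)-\ell(z)|\le C\epsilon|z|^2\ \text{ for }|z|\le c/\epsilon,\qquad 2\log\lambda_n(f_0(x_0)+\epsilon m)=\Lambda_0(m).
\end{equation}
The constants are uniform over $\mathcal F_d(x_0,K)$.

\subsection{Level sets and a crude bound}

For a finitely supported signed measure $w$ let
\[
\Gamma[w](z)=\max_{U\ni z}w(U)-\max_{U\not\ni z}w(U),
\]
where $U$ ranges over upper sets. Put $W_t=\sum_i(Y_i-\epsilon t)\delta_{X_i}$ and $\Gamma_t=\Gamma[W_t]$. Since $W_t(U)=\ip\rho{1_U}+\epsilon\ip{F-t}{1_U}$, the set $\{F>t\}$ maximizes $W_t$.

\begin{lemma}\label{lem:level}
(a) Let $U$ maximize $w'$ among upper sets containing $z$, and let $V$ maximize $w$ among those not containing $z$. Then
\[
\Gamma[w](z)-\Gamma[w'](z)\ge(w-w')(U\setminus V).
\]
In particular, $\Gamma_t(z)$ is nondecreasing in each response and nonincreasing in $t$.

(b) We have
\begin{equation}\label{layer}
\Lambda_z(m)=2\epsilon\int_{-\infty}^m(\Gamma_t(z))_-\,dt+2\epsilon\int_m^\infty(\Gamma_t(z))_+\,dt,
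\end{equation}
and at most one term is nonzero. If both minimizations defining $\Lambda_z(m)$ are restricted to functions with values in $[t_1,t_2]\ni m$, then \eqref{layer} holds with the integrals restricted to $[t_1,t_2]$.
\end{lemma}

\begin{proof}
(a) We have $\Gamma[w](z)\ge w(U\cup V)-w(V)$ and $\Gamma[w'](z)\le w'(U)-w'(U\cap V)$.

(b) If $\Psi$ has values in $[t_1,t_2]$, then
\[
\RSS(\Psi)=\RSS(t_1)-2\epsilon\int_{t_1}^{t_2}W_t(\{\Psi>t\})\,dt .
\]
Add $z$ to the design as a point of weight zero, and work on this finite ordered set. The constraint says that $z\in\{\Psi>t\}$ exactly when $t<m$.

With or without the constraint, the integrand can be maximized for each $t$ separately, because the smallest maximizers are nested. Indeed, let $U,U'$ be those at $t<t'$. Then $U\cup U'$ is feasible at $t$ and $U\cap U'$ is feasible at $t'$. Thus $W_{t'}(U'\setminus U)\le W_t(U'\setminus U)\le0$, which forces $U'\subset U$. Subtracting the two minima gives the restricted formula. Taking $[t_1,t_2]$ large gives \eqref{layer}.
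\end{proof}

If there are design points below and above $z$, the zero set of $\Lambda_z$ is $[F_-(z),F_+(z)]$. In that case
\begin{equation}\label{Fpm}
F_-(z)=\sup\{t:\Gamma_t(z)>0\},\qquad F_+(z)=\inf\{t:\Gamma_t(z)<0\}.
\end{equation}

\begin{lemma}\label{lem:crude}
Let $R=\epsilon^{-1/2}L^{C_0}$ with $C_0$ large. In any model, w.o.p.\ $\max_i|\xi_i|\le L$ and the following hold.

(a) Let $\mu$ be $\sum_i\xi_i\delta_{X_i}$ or $\sum_i\delta_{X_i}-\mathrm{Leb}$. For all boxes $B\subset D$ and upper sets $U$,
\[
|\mu(B)|\la(1+|B|)^{1/2},\qquad |\mu(B\cap U)|\la(1+|B|)^{1-1/d}.
\]
Hence $|\int_{B\cap U}\Psi\,d\mu|\la(1+|B|)^{1-1/d}\sup_B|\Psi|$ for monotone $\Psi$.

(b) If $[y,y+R\one]\subset D$ and $t<h(y)-R$, then $W_t(U\cup O_y)>W_t(U)$ for every upper set $U\not\ni y+R\one$. The reflected statement holds for the removal of a lower orthant. Consequently, whenever $z\pm R\one\in D$,
\begin{equation}\label{apriori}
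h(z-R\one)-R\le F_-(z)\le F_+(z)\le h(z+R\one)+R .
\end{equation}
\end{lemma}

\begin{proof}
(a) For the counts, apply Bernstein's inequality to boxes with corners in a grid of polynomially small mesh, and sandwich the other boxes. Given the design, boxes cut out polynomially many sets of points, so the Gaussian tail bound handles the marks. This proves the first bound.

Next divide $B$ into $2^{jd}$ congruent half-open boxes. In each diagonal chain of these boxes, at most one is neither inside nor outside $U$. So at most $d2^{j(d-1)}$ boxes are undecided. Refine them until $2^{jd}\asymp1+|B|$. Then $B\cap U$ consists of $O(2^{j(d-1)})$ boxes of each generation $j$, together with parts of the last undecided boxes. On each of the latter, $\mu$ has total variation $\la1$. Summing $2^{j(d-1)}(1+2^{-jd}|B|)^{1/2}$ over $j$ gives the second bound. The last claim follows by integrating over the level sets of $\Psi$.

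(b) Let $E=(O_y\cap D)\setminus U$ and $v=\sup_{z\in E}|[y,z]|\ge R^d$. By (a), $E$ contains at least $v/3$ points. Cut each side of $O_y\cap D$ at the distances $2^j$, $j\ge-CL$, from $y$. This produces $\la1$ boxes, and each one that meets $E$ has volume at most $v$. By (a), the sum of the marks in $E$ is $\la v^{1-1/d}$ in absolute value. Their average is therefore $\la1/R$ in absolute value, which is less than $\epsilon R$ for large $C_0$. Hence $W_t(E)>0$. Finally, \eqref{apriori} follows from \eqref{Fpm}.
\end{proof}

\subsection{Comparison with the geometric mean}

Fix a normalized model. Put $T=S/L$, $T_1=(d+2)2^{d+1}T$ and $R_1=(d+3)R$. The \emph{reference model} has the same $\epsilon$ and $N$, the box $[0,T_1]^d$, and the signal
\[
G(z)=d(z_1\cdots z_d)^{1/d}.
\]
We mark its quantities with a star and put $u=F^\star-G$. Let
\[
\Omega=\{y\ge T\one:G(y)\le2dT\}\subset[T,2^dT]^d,\qquad\text{so that }|\Omega|\asymp T^d .
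\]
Call a family of events $(E_y)_{y\in\Omega}$ \emph{negligible} if $|\Omega|^{-1}\int_\Omega\Prob(E_y)\,dy\to0$.

\begin{lemma}\label{lem:comp}
There is $1\le\eta\la1$ with the following property. For each $y\in\Omega$, the two models can be coupled so that w.o.p.
\[
\Gamma_t(0)\ge\Gamma^\star_{G(y)+\eta+t}(y)\quad\text{for all }|t|\le R_1,\qquad F(0)\ge u(y)-\eta .
\]
\end{lemma}

\begin{proof}
Let $\gamma=G(y)/d\in[T,2T]$. The map $z\mapsto(y_k(1+z_k/\gamma))_k$ is diagonal and sends $0$ to $y$. The preimage $D_y$ of $[0,T_1]^d$ has lowest corner $-\gamma\one$ and satisfies $[-\gamma,d\gamma]^d\subset D_y\subset D$. We realize the reference model with the marked points in $D_y$. In the coordinates $z$ its signal is $G(y)+h_\gamma(z)$, where
\[
h_\gamma(z)=d\gamma\Big\{\prod_k(1+z_k/\gamma)^{1/d}-1\Big\}.
\]
Let $w=W_t$, and let $w'$ have the weights $\xi_i+\epsilon(h_\gamma(X_i)-\eta-t)$ on $D_y$. Take $U$ and $V$ as in Lemma \ref{lem:level}(a) at the point $0$. We may assume $U\subset O_{-\gamma\one}$. Put $R'=4R_1$.

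Apply Lemma \ref{lem:crude}(b) to $V$, adding orthants that do not contain $0$. By \eqref{reg}, $V$ contains $R'\one$. It also contains the $d$ points $-\gamma\one+(d+1)\gamma e_k$, at which $\ell=\gamma$. Similarly $-R'\one\notin U$, because $h_\gamma(s\one)=ds$. Therefore every $z\in U\setminus V$ satisfies
\[
z\in[-\gamma,d\gamma]^d,\qquad |z|_\infty\le R'+\omega(z),\qquad\text{where }\omega(z)=\max_kz_k-\min_kz_k .
\]

For $x\in[0,\infty)^d$, the arithmetic mean exceeds the geometric mean by at least $d^{-1}(\sqrt{\max_k x_k}-\sqrt{\min_k x_k})^2$. To see this, replace the two extreme entries by their geometric mean. On $U\setminus V$ we obtain
\[
h_\gamma\le\ell-\frac{\omega^2}{4(d+1)\gamma},\qquad h\ge\ell-C\Big(1+\frac{R'^2+\omega^2}{S}\Big).
\]
Since $\gamma/S\to0$, it follows that $h\ge h_\gamma-\eta$ there, with $\eta=C(1+R'^2/S)\la1$. The two measures have the same atoms in $U\setminus V$, so $(w-w')(U\setminus V)\ge0$. This proves the first claim.

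By \eqref{apriori}, $F_\pm(0)$ and $F^\star_\pm(y)-G(y)-\eta$ lie in $(-R_1,R_1)$. The second claim now follows from \eqref{Fpm}.
\end{proof}

Define
\[
J_y=2\epsilon\int_{-R_1}^{\eta}\big(\Gamma^\star_{G(y)+t}(y)\big)_-\,dt .
\]
By Lemma \ref{lem:comp} and \eqref{apriori}, for every $y\in\Omega$, w.o.p.
\begin{equation}\label{dom}
2\epsilon\int_{-\infty}^0(\Gamma_t(0))_-\,dt\le J_y .
\end{equation}
The next lemma shows that the median of $J_y$ is asymptotically zero for a suitable $y$.

\begin{lemma}\label{lem:median}
There is a nonrandom $y\in\Omega$ with $\Prob(J_y\le\epsilon^{1/4})\ge1/2-o(1)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the average bias.} Let $\Sigma=O_{T\one}\cap\{F^\star\le2dT\}$ and $B=[T,2^{d+1}T]^d$. By \eqref{apriori}, w.o.p.\ $|u|\lesssim R$ on $B$, and so $\Sigma\subset B$. The function $1_\Sigma+1_{\{F^\star>2dT\}}$ is monotone, which gives $\ip{\rho^\star}{1_\Sigma}\le0$. As $\rho^\star=\xi-\epsilon u$, Lemma \ref{lem:crude}(a) yields
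\[
-\ip{u}{1_\Sigma}\le-\epsilon^{-1}\ip{\xi}{1_\Sigma}\la\epsilon^{-1}T^{d-1}\la T^d .
\]
Both $F^\star$ and $G$ are monotone and $O(T)$ on $B$. By the same lemma, replacing $\ip u{1_\Sigma}$ by $\int_\Sigma u$ costs $\la T^d$. The symmetric difference of $\Sigma$ and $\Omega$ has volume $O(RT^{d-1})$. Replacing $\Sigma$ by $\Omega$ thus costs $O(R^2T^{d-1})\la T^d$. Hence
\begin{equation}\label{bias}
-|\Omega|^{-1}\int_\Omega\E u(y)\,dy\la1 .
\end{equation}

\emph{Step 2: symmetry.} Let $Z$ be the fit at $0$ in the model with box $[-S,S]^d$ and signal $\ell$. By reflection, $Z$ has a symmetric law. Lemma \ref{lem:comp} applies to this model and gives couplings in which $Z-u(y)+\eta\ge0$ w.o.p. By \eqref{bias}, the mean of this variable, averaged over $\Omega$, is $\la1$. By Markov's inequality there is $\eta\le\eta_1\la1$ such that the events $\{u(y)<Z-\eta_1\}$ are negligible.

\emph{Step 3: removing the shift.} Let $s_1=L\eta_1$ and
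\[
E_k=\{y\in\Omega:\ u(y)\ge-\eta_1,\ \ F^\star(y+s_1e_k)<G(y)+\eta\}.
\]
Suppose that $y$ and $y'=y+se_k$ lie in $E_k$, with $0\le s\le s_1$. Then $G(y')-\eta_1\le F^\star(y')<G(y)+\eta$, so $s\lesssim\eta_1$. Integrating along lines gives $|E_k|\lesssim|\Omega|/L$. The events $\{y\in E_k\}$ are therefore negligible.

As $\Prob(Z\ge0)\ge1/2$, Steps 2 and 3 provide a point $y$ such that, with probability at least $1/2-o(1)$,
\[
F^\star(y+s_1e_k)\ge G(y)+\eta\quad\text{for all }k .
\]
On this event and for $-R_1\le t<\eta$, the maximizer $\{F^\star>G(y)+t\}$ contains all of $O_y$ outside the cube $[y,y+s_1\one]$. W.o.p.\ this cube holds $\la1$ points, each of weight $\la1$ in absolute value. Adding $O_y$ to the maximizer shows that $(\Gamma^\star_{G(y)+t}(y))_-\la1$. Hence $J_y\la\epsilon R_1\la\epsilon^{1/2}$.
\end{proof}

\subsection{Isoperimetry with a random design}

Call a function $f$ of the $N$ trials \emph{$\kappa$-admissible} if it has two properties:
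\begin{enumerate}
\item it is Lipschitz and nonincreasing in each mark;
\item deleting any point gives a value between those obtained by setting its mark to $\kappa$ and to $-\kappa$.
\end{enumerate}
Let $\partial_if$ be the derivative in the $i$th mark, taken as $0$ if the trial is empty. Let $\E_i$ and $\Var_i$ refer to the $i$th trial alone, and put $I=\varphi\circ\Phi^{-1}$.

\begin{lemma}\label{lem:iso}
Let $f$ be $\kappa$-admissible, with $\kappa\le1$.

(a) $\Var_if\le(1+C\kappa)\E_i(\partial_if)^2$. Hence $\Var f\le(1+C\kappa)\E|\nabla f|^2$.

(b) Suppose that $f$ takes values in a fixed compact subset of $(0,1)$, that $|\partial_if|\le\theta$ for all $i$, and that $\kappa+\theta L\to0$. Then
\[
I(\E f)\le(1+o(1))\,\E\sqrt{I(f)^2+|\nabla f|^2}+o(1).
\]
\end{lemma}

\begin{proof}
(a) We adapt the argument for Chernoff's inequality \cite{Che81}. Fix the other trials, and let $f^0$ be the value when trial $i$ is empty. For each location $X_i$ there is a mark $s\in[-\kappa,\kappa]$ at which $f=f^0$. By the Cauchy--Schwarz inequality and Fubini's theorem,
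\[
\E_{\xi_i}(f-f^0)^2\le\int(\partial_if(v))^2k(v)\,dv,\qquad
k(v)=\begin{cases}\varphi(v)-s\Phi(-v),&v>s,\\ \varphi(v)+s\Phi(v),&v<s.\end{cases}
\]
Mills' ratio is bounded on $[-1,\infty)$, so $k\le(1+C\kappa)\varphi$. Now use $\Var_if\le\E_i(f-f^0)^2$ and the Efron--Stein inequality.

(b) Let $g$ be a function of one trial satisfying the hypotheses, with mean $\bar g$. Let $E$ be the event that the trial has a mark with $|\xi|>L$. Off $E$ we have $|g-\bar g|\lesssim\theta L$. Since $I''=-1/I$, Taylor expansion gives
\begin{align*}
\sqrt{I(g)^2+\beta(\partial g)^2}\ge{}& I(\bar g)+I'(\bar g)(g-\bar g)-C1_E\\
&+\frac{(1-C\theta L)\beta(\partial g)^2-(1+C\theta L)(g-\bar g)^2}{2I(\bar g)}
\end{align*}
for $1\le\beta\le2$. By (a), with $\beta=1+C'(\kappa+\theta L)$ and $C'$ large,
\begin{equation}\label{onestep}
I(\bar g)\le\E\sqrt{I(g)^2+\beta(\partial g)^2}+C\Prob(E).
\end{equation}

We now tensorize as in \cite{Bob97}. The conditional expectation $f_k$ of $f$ given the first $k$ trials inherits the hypotheses. Put
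\[
\zeta_k=\Big(I(f_k)^2+\beta\sum_{j\le k}(\partial_jf_k)^2\Big)^{1/2}.
\]
For $j<k$ we have $\partial_jf_{k-1}=\E_k\partial_jf_k$. Convexity of the Euclidean norm and \eqref{onestep} then give $\zeta_{k-1}\le\E_k\zeta_k+C\Prob(E)$. Sum over $k$, and note that $N\Prob(E)=2|D|\Phi(-L)\to0$.
\end{proof}

\begin{proposition}\label{prop:main}
Suppose that a model is regular at $(z,m)$. Then

(a) $\limsup\Prob(\Lambda_z(m)>t^2)\le2\Phi(-t)$ for every $t>0$;

(b) $\Lambda_z(m)\le L^4$ w.o.p.
\end{proposition}

\begin{proof}
Normalize the model, take $y$ from Lemma \ref{lem:median}, and put $r=\sqrt{J_y}$. By \eqref{layer}, \eqref{dom} and reflection, it suffices to show that $\limsup\Prob(r\ge t)\le\Phi(-t)$ and that $r\le L^2$ w.o.p.

By Lemma \ref{lem:level}(b), $J_y=\mathrm{dist}^2(Y,\mathcal K')-\mathrm{dist}^2(Y,\mathcal K)$ for closed convex sets $\mathcal K'\subset\mathcal K$. Here $\mathcal K$ consists of the vectors $(\epsilon\Psi(X_i))_i$ with $\Psi$ monotone and $G(y)-R_1\le\Psi\le G(y)+\eta$. The set $\mathcal K'$ adds the constraint $\Psi(y)=G(y)+\eta$. With $\Pi,\Pi'$ the two projections,
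\[
\nabla J_y=2(\Pi Y-\Pi'Y),\qquad \|\Pi Y-\Pi'Y\|^2\le J_y .
\]
Thus $|\nabla r|\le1$ and $|\partial_iJ_y|\le2\epsilon(R_1+\eta)\la\epsilon^{1/2}$.

Let $\kappa=C\epsilon T\le C/L$. A point with mark $\kappa$ has nonnegative weight at all levels entering $J_y$, and a point with mark $-\kappa$ has nonpositive weight. Deleting a point amounts to giving it weight zero. By Lemma \ref{lem:level}(a), $J_y$ is $\kappa$-admissible, and so is any nondecreasing Lipschitz function of it.

(a) Fix $B$ large and $b>0$ with $3Bb<t$. For $s\in[2Bb,t-Bb]$, let $g_s$ be $(r-s)/b$ truncated to $[-B,B]$, and put $p(s)=\E\Phi(g_s)$. The gradient of $g_s$ vanishes unless $r\ge Bb$. So Lemma \ref{lem:iso}(b) applies to $\Phi(g_s)$, and for almost every $s$,
\begin{align*}
I(p(s))&\le\sqrt{1+b^{-2}}\;\E\big[\varphi(g_s)1_{|g_s|<B}\big]+\varphi(B)+o(1)\\
&=-\sqrt{1+b^2}\,p'(s)+\varphi(B)+o(1),
\end{align*}
uniformly in $s$. Lemma \ref{lem:median} gives $p(2Bb)\le\frac12+\Phi(-B)+o(1)$. Also $p(t-Bb)\ge\Phi(B)\Prob(r\ge t)$.

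Suppose that $\Prob(r\ge t)\to\pi>0$ along a subsequence. Then $I(p(s))\ge c_\pi>0$ on our interval, with $c_\pi$ independent of $B$ and $b$. Dividing by $I(p)$ and integrating, we get
\[
\Phi^{-1}\big(\Phi(B)\pi\big)\le\Phi^{-1}\big(\tfrac12+\Phi(-B)\big)-\frac{(t-3Bb)(1-\varphi(B)/c_\pi)}{\sqrt{1+b^2}} .
\]
Letting $b\to0$ and then $B\to\infty$ shows that $\pi\le\Phi(-t)$.

(b) We use the argument of \cite{GM83}. For $s\ge1$, apply Lemma \ref{lem:iso}(a) to $(r-s)/b$ truncated to $[0,1]$. This gives
\[
\Prob(r\le s)\Prob(r>s+b)\le Cb^{-2}\Prob(r>s).
\]
Since $\Prob(r\le1)\ge1/3$, a large constant $b$ yields $\Prob(r>s+b)\le\frac12\Prob(r>s)$. Hence $\Prob(r>L^2)\le 2^{-cL^2}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:chi} and \ref{thm:CI}}

Theorem \ref{thm:chi} follows from \eqref{resc} and Proposition \ref{prop:main}(a). It implies the coverage statement of Theorem \ref{thm:CI}, because $\hat\sigma^2$ is consistent. For the length we use the following bound.

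\begin{lemma}\label{lem:point}
W.o.p.\ the following holds whenever $z\pm A\one\in D$. For all $m_1,m_2\in\R$ and all monotone $\Psi$,
\begin{align*}
\Psi(z)&\ge m_1-2A\big\{\dev(\Psi)^{1/2}+\Lambda_{z-A\one}(m_1)^{1/2}\big\},\\
\Psi(z)&\le m_2+2A\big\{\dev(\Psi)^{1/2}+\Lambda_{z+A\one}(m_2)^{1/2}\big\}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Psi'$ attain $\Lambda_{z-A\one}(m_1)$. Then $\Psi'-\Psi\ge m_1-\Psi(z)$ on the cube $[z-A\one,z]$, which contains at least $A^d/4$ points. By \eqref{dev},
\[
\epsilon\|\Psi'-\Psi\|\le\dev(\Psi)^{1/2}+\dev(\Psi')^{1/2}.
\]
Since $\epsilon^2A^{d+2}=1$, the first bound follows. The second is its reflection.
\end{proof}

We have $\epsilon A^2\le1$, so the model \eqref{resc} is regular at $(\pm A\one,\pm dA)$. By Proposition \ref{prop:main}(a), the two statistics $\Lambda_{\pm A\one}(\pm dA)$ are $\OP(1)$. Lemma \ref{lem:point} then shows that $\sup\{|m|:\Lambda_0(m)\le C\}=\OP(A)$. As $\epsilon A\asymp n^{-1/(d+2)}$, Theorem \ref{thm:CI} is proved.\qed

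\medskip
We record a uniform version for later use. Let $1/\epsilon\la S\le1/\epsilon$. Suppose that the $S$-neighbourhood of a box $B$ lies in $D$, and that on it $h$ has gradient in $[1/C,C]^d$ and Hessian $O(1/S)$. Apply Lemma \ref{lem:point} and Proposition \ref{prop:main}(b) at the points of $\mathbb Z^d$ near $B$, and interpolate by monotonicity. W.o.p.,
\begin{equation}\label{sup}
\sup_B|\Psi-h|\la A\qquad\text{for all monotone }\Psi\text{ with }\dev(\Psi)\le L^4 .
\end{equation}

\section{Proof of Theorem \ref{thm:short}}

In this appendix $d\ge3$, so that
\begin{equation}\label{small}
\epsilon A^2=A^{-(d-2)/2}\le A^{-1/2}.
\end{equation}
All designs are Poisson until the last step.

\subsection{The surface tension}

Let $Q$ be a box, $a\in(0,\infty)^d$ and $b>0$. Define $M(Q,a,b)$ as the supremum of $\sum_{X_i\in Q}\xi_iv(X_i)$ over all $v$ such that $|v|\le b$ and $x\mapsto a\cdot x+v(x)$ is monotone on $Q$. Define $M_0(Q,a,b)$ in the same way, with the further condition that $v=0$ on $\partial Q$. We extend such $v$ by zero outside $Q$.

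\begin{lemma}\label{lem:cell}
There is $\tau_*\in(0,\infty)$ such that $\tau(a)=\tau_*(a_1\cdots a_d)^{1/d}$ has the following property. For $a\in[1/C,C]^d$, cubes $Q$ of side $l$, and $2\le b\le l$,
\begin{align*}
\E M(Q,a,b)/|Q|&\le\tau(a)+C(b/l)\log^Cb,\\
\E\big(\tau(a)-M_0(Q,a,b)/|Q|\big)_+&\le C(b/l+b^{-1/2})\log^Cb .
\end{align*}
\end{lemma}

\begin{proof}
Let $Q$ be a box with smallest side $l\ge b$, and let $v$ be feasible for $M$. Truncate $v(x)$ at $\pm\min\{b,c\,\mathrm{dist}(x,\partial Q)\}$, where $c=\min_ka_k$. A median of monotone functions is monotone, so the result is feasible for $M_0$. It differs from $v$ only on $O(|Q|/(lb^{d-1}))$ cubes of side $b$. On each of them, the change is a difference of two monotone functions of size $O(b)$. Lemma \ref{lem:crude}(a), with $\epsilon=1/b$, gives
\begin{equation}\label{gap}
0\le\E(M-M_0)/|Q|\le C(b/l)\log^Cb .
\end{equation}

Over partitions into boxes, $\E M$ is subadditive and $\E M_0$ is superadditive. So $\E M/|Q|$ and $\E M_0/|Q|$ have a common limit $s(a,b)$ as $l\to\infty$, and
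\[
\E M_0/|Q|\le s(a,b)\le\E M/|Q|\qquad\text{for every }Q .
\]
The limit is positive, since $M_0\ge0$ and $M_0>0$ with positive probability. It is nondecreasing in $b$. A diagonal map shows that $s(a,b)=\gamma s(\one,b/\gamma)$, where $\gamma=(a_1\cdots a_d)^{1/d}$.

To compare $b$ with $2b$, take $\epsilon=b^{-(d+2)/2}\log^{C_1}b$. Consider the model with signal $\ell$ on a cube $Q$ of side $\epsilon^{-4}$. Its error $u=F-\ell$ maximizes $\ip\xi v-\epsilon\|v\|^2/2$ among all $v$ with $\ell+v$ monotone. Hence
\[
\E\ip\xi u\ge\E M(Q,\one,2b)-2\epsilon b^2|Q|,\qquad \epsilon\|u\|\le\|\xi\| .
\]
If $C_1$ is large, \eqref{sup} shows that w.o.p.\ $|u|\le b$ outside a boundary layer of volume $O(\epsilon^3|Q|)$. Let $\bar u$ be $u$ truncated at $\pm b$. Then $\ip\xi{\bar u}\le M(Q,\one,b)$, and the Cauchy--Schwarz inequality gives $\E|\ip\xi{u-\bar u}|\lesssim\epsilon^{1/2}|Q|$. Together with \eqref{gap}, this yields
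\[
s(\one,2b)\le s(\one,b)+Cb^{-1/2}\log^Cb .
\]
Summing over dyadic scales, $\tau_*=\lim_{b\to\infty}s(\one,b)$ is finite, and $0\le\tau(a)-s(a,b)\le Cb^{-1/2}\log^Cb$.

Finally, adding a point with mark $\xi$ changes $M_0$ by at most $b|\xi|$. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP18} gives $\Var M_0\le b^2|Q|$. Both claims follow.
\end{proof}

\subsection{The dual flow}

We now work in the reference model and drop the stars. Let $\kappa=A^{-1/16}$. On the same marked points we consider the $d+1$ signals
\[
h^0=G,\qquad h^k(z)=G(z)+\kappa z_k\quad(1\le k\le d).
\]
Superscripts indicate the signal, and $\dev$ refers to $h^0$. Put
\[
B_1=[T/2,\,2^{d+1}T]^d,\qquad B_2=[T/3,\,(2^{d+1}+1)T]^d .
\]
Let $\mathcal G$ be the event that Lemma \ref{lem:crude} holds and that \eqref{sup} holds on $B_2$ for all $d+1$ signals. It holds w.o.p.

Fix one signal. The Lagrange multipliers of the order constraints are numbers $q_e\ge0$, indexed by pairs $e=(i,j)$ with $X_i\le X_j$ and $F_i=F_j$. They satisfy
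\[
\ip\rho v=-\sum_eq_e\{v(X_j)-v(X_i)\}\qquad\text{for all }v .
\]
We take the multipliers of least norm. Identify $e$ with the oriented segment from $X_i$ to $X_j$, and define the vector measure $q(B)=\sum_eq_e\int_{e\cap B}dx$. Its components are nonnegative.

For Lipschitz $\chi$ and a difference $\Psi$ of monotone functions, let
\[
\nu(\chi,\Psi)=\sum_eq_e\int_e\chi\,d\Psi ,
\]
where the integrals are Riemann--Stieltjes. This is nonnegative if $\chi\ge0$ and $\Psi$ is monotone, and $\nu(\chi,F)=0$. Integration by parts gives
\begin{equation}\label{ibp}
\ip\rho{\chi\Psi}=-\nu(\chi,\Psi)-\int\Psi\,\nabla\chi\cdot dq .
\end{equation}

Tile $\R^d$ by cubes $Q$ of side $l_0=A^{3/4}$, with centres $z_Q$, and put
\[
\delta_Q=\sum_{k=0}^d\big|q^k(Q)/|Q|-\nabla\tau(\nabla h^k(z_Q))\big| .
\]

\begin{lemma}\label{lem:flux}
$\E\big[1_{\mathcal G}\sum_{Q\subset B_1}|Q|\,\delta_Q\big]\la T^dA^{-1/8}$.
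\end{lemma}

\begin{proof}
Fix $k$ and drop the superscript. Work on $\mathcal G$, and write $u=F-h$, $a_Q=\nabla h(z_Q)$, $\bar q_Q=q(Q)/|Q|$ and $\theta=A^{-1/8}$.

\emph{Step 1: a lower bound on each cube.} Let $Q\subset B_2$, and let $v$ be feasible for $M_0(Q,a,A^{1/2})$. The function $a\cdot x+v$ is monotone along each segment, so $\ip\rho v\le a\cdot q(Q)$. Also $\rho=\xi-\epsilon u$ with $|u|\la A$. By Lemma \ref{lem:cell} and \eqref{small}, there are random variables $r_Q\ge0$ with $\E r_Q\la A^{-1/4}$ such that
\[
a\cdot\bar q_Q\ge\tau(a)-r_Q\qquad\text{for }a=a_Q\text{ and }a=a_Q\pm\theta e_j,\ 1\le j\le d .
\]
Hence $\Delta_Q:=a_Q\cdot\bar q_Q-\tau(a_Q)+r_Q\ge0$. Expanding $\tau$ around $a_Q$ gives
\begin{equation}\label{polar}
|\bar q_Q-\nabla\tau(a_Q)|\lesssim\theta+\Delta_Q/\theta .
\end{equation}

\emph{Step 2: the total mass of $q$.} We have $|F|\le\max_i|Y_i|/\epsilon\la1/\epsilon$. The projection inequality and Lemma \ref{lem:crude}(a) give $\epsilon\|u\|^2\le\ip\xi u\la T^d$. Therefore
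\begin{equation}\label{mass}
\one\cdot q(\R^d)=-\ip\rho\ell=-\ip\xi\ell+\epsilon\ip u\ell\la T^d\epsilon^{-1/2}.
\end{equation}

\emph{Step 3: an upper bound on average.} Choose $0\le\chi\le1$ equal to $1$ on $B_1$, with $|\nabla\chi|\lesssim1/T$ and support at distance at least $T/12$ inside $B_2$. Since $\nu(\chi,h)=-\nu(\chi,u)$, \eqref{ibp} gives
\[
\int\chi\,\nabla h\cdot dq=\ip\rho{\chi u}+\int u\,\nabla\chi\cdot dq\le\ip\xi{\chi u}+\int u\,\nabla\chi\cdot dq .
\]
By \eqref{mass} and \eqref{small}, the last integral is $\la T^dA\epsilon^{1/2}\le T^dA^{-1/4}$.

To bound $\ip\xi{\chi u}$, tile space by cubes $P$ of side $\epsilon^{-1/2}$ with centres $z_P$. Freezing $\chi$ at the centres again costs $\la T^dA\epsilon^{1/2}$. On $P$, the signal $h$ differs from its tangent plane at $z_P$ by a nonrandom function $\psi_P$ with $|\psi_P|\la1$. So for some nonrandom $b\la A$,
\[
\ip\xi{u1_P}\le M(P,\nabla h(z_P),b)+|\ip\xi{\psi_P1_P}| .
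\]
The last term has mean $\la|P|^{1/2}$. Lemma \ref{lem:cell} now yields
\[
\E\Big[1_{\mathcal G}\int\chi\,\nabla h\cdot dq\Big]-\int\chi\,\tau(\nabla h)\,dx\la T^dA^{-1/4}.
\]
By \eqref{mass}, freezing $\chi\nabla h$ and $\chi\tau(\nabla h)$ on the cubes $Q$ costs $\la T^dl_0\epsilon^{1/2}\le T^dA^{-1/4}$. Hence
\[
\E\Big[1_{\mathcal G}\sum_Q\chi(z_Q)|Q|\Delta_Q\Big]\la T^dA^{-1/4}.
\]
Combining this with \eqref{polar} proves the lemma.
\end{proof}

\subsection{Rigidity along level surfaces}

Put $H=A^{0.99}$. Choose a constant $c_1\in(0,1/4)$ such that $G(y)-G(y-2c_1H\one)\le H/2$ on $\Omega$. From now on $\chi$ is a smooth probability density supported in $[-c_1,c_1]^d$. Define
\[
\chi_z(x)=H^{-d}\chi\Big(\frac{x-z}H\Big),\qquad \Psi_H(z)=\int\chi_z\Psi\,dx,\qquad \bar\delta(z)=H^{-d}\sum_Q|Q|\delta_Q ,
\]
where the sum is over the cubes that meet the support of $\chi_z$.

We use two elementary estimates. For a nonnegative measure $\mu$, a number $j\ge0$ and a bounded function $\psi$,
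\begin{equation}\label{replace}
\Big|\int_Q\psi\,d\mu-j\int_Q\psi\,dx\Big|\le|Q|\Big(\sup_Q|\psi|\cdot\Big|\frac{\mu(Q)}{|Q|}-j\Big|+j\osc_Q\psi\Big).
\end{equation}
If $\Psi$ is monotone with oscillation $\la A$ on the cubes meeting the support of $\chi_z$, then telescoping along diagonals gives
\begin{equation}\label{osc}
\sum_Q|Q|\osc_Q\Psi\la Al_0H^{d-1},
\end{equation}
with the sum over the same cubes.

\begin{lemma}\label{lem:rigid}
The following holds on $\mathcal G$. Let $\Psi$ be monotone with $\dev(\Psi)\le L^4$. Let $z$ be within distance $T/4$ of $\Omega$, and let $e$ be a unit vector with $|e\cdot\nabla G(z)|\le\kappa$. Then
\[
|e\cdot\nabla\Psi_H(z)|\la A^{0.01}\big(\kappa+\bar\delta(z)/\kappa\big).
\]
\end{lemma}

\begin{proof}
Put $\tilde\Psi=\Psi-G(z)$, $a=\nabla G(z)$ and $g=\nabla\Psi_H(z)=-\int\tilde\Psi\,\nabla\chi_z\,dx$. By \eqref{sup}, $|\tilde\Psi|\la A$ within distance $CH$ of $z$. Hence $|g|\la A/H=A^{0.01}$.

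Fix $k\ge1$ and subtract the identities \eqref{ibp} for $h^k$ and $h^0$. We have
\[
\nu^k(\chi_z,\tilde\Psi)\ge0,\qquad \nu^0(\chi_z,\tilde\Psi)\la H^{-d}/\epsilon,\qquad |\rho^k-\rho^0|\la\epsilon A\ \text{ on }B_2,
\]
where the second bound comes from \eqref{dev}. Therefore
\[
\int\tilde\Psi\,\nabla\chi_z\cdot d(q^k-q^0)\la H^{-d}/\epsilon+\epsilon A^2\lesssim A^{-0.47}.
\]
Now replace $dq^k$ by $\nabla\tau(a+\kappa e_k)\,dx$ and $dq^0$ by $\nabla\tau(a)\,dx$. By \eqref{replace} and \eqref{osc}, the error is
\[
\la\frac AH\Big(\bar\delta(z)+\frac HT\Big)+\frac{Al_0}{H^2}\la A^{0.01}\big(\bar\delta(z)+\kappa^2\big).
\]
We conclude that
\[
-\big(\nabla\tau(a+\kappa e_k)-\nabla\tau(a)\big)\cdot g\la A^{0.01}\big(\bar\delta(z)+\kappa^2\big).
\]

Let $x_j=g_j/a_j$, and let $\bar x$ be the mean of the $x_j$. From the explicit form of $\tau$, the left side equals
\[
\frac{\kappa\,\tau(a)}{d\,a_k}(x_k-\bar x)+O(\kappa^2|g|).
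\]
Thus $x_k-\bar x\la A^{0.01}(\kappa+\bar\delta(z)/\kappa)$ for every $k$. These numbers sum to zero, so their absolute values obey the same bound, and so does $|g-\bar xa|$. Finally, $|\bar x\,e\cdot a|\la A^{0.01}\kappa$.
\end{proof}

\subsection{Completion of the proof}

For $y\in\Omega$, let $E_y$ be the event that some monotone $\Psi$ has
\[
\dev(\Psi)\le L^4\qquad\text{and}\qquad\Psi(y)\le G(y)-H .
\]
We claim that the family $(E_y)$ is negligible.

Put $z_0=y-2c_1H\one$ and $z_*=y-c_1H\one$. By Proposition \ref{prop:main}(b), w.o.p.\ there is a monotone $\Psi'$ with $\Psi'(z_0)=G(z_0)$ and $\dev(\Psi')\le L^4$. On $E_y$, the difference $w=\Psi'-\Psi$ is at least $H/2$ on $[z_0,y]$. Hence $w_H(z_*)\ge H/2$. By \eqref{dev},
\begin{equation}\label{norm}
\epsilon^2\|w\|^2\le4L^4 .
\end{equation}

We propagate the lower bound on $w_H$ along the tangent plane. Let
\[
\mathcal X=\{x\in H\mathbb Z^d:\ \ell(x)=0,\ |x|\le HA^{0.04}\},\qquad z(x)=z_*+(y_kx_k/T)_k .
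\]
The set $\mathcal X$ has $\asymp A^{0.04(d-1)}$ elements, and the supports of the functions $\chi_{z(x)}$ are disjoint. The vector $z(x)-z_*$ is orthogonal to $\nabla G(y)$. Along the segment from $z_*$ to $z(x)$ we have $|\nabla G-\nabla G(y)|\lesssim A^{1.03}/T=o(\kappa)$. Lemma \ref{lem:rigid}, applied to $\Psi$ and to $\Psi'$, gives on $\mathcal G$
\begin{equation}\label{prop}
|w_H(z(x))-w_H(z_*)|\la HA^{0.05}\int_0^1\big(\kappa+\bar\delta(z(sx))/\kappa\big)\,ds .
\end{equation}

The right side does not depend on $\Psi$ or $\Psi'$. For fixed $s$ and $x$, the map $y\mapsto z(sx)$ is affine with Jacobian $1+o(1)$. By Lemma \ref{lem:flux}, the expectation of the right side on $\mathcal G$, averaged over $y\in\Omega$, is $\la HA^{0.05}\kappa=HA^{-0.0125}$. We apply Markov's inequality. Outside a negligible family of events, $E_y$ implies that $w_H(z(x))\ge H/4$ for at least half of the points $x\in\mathcal X$.

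Let $z=z(x)$ be such a point. Apply \eqref{replace} to the counting measure of the design, using Lemma \ref{lem:crude}(a), \eqref{osc} and the bound $|w|\la A$. This gives
\[
|\ip{\chi_z}w-w_H(z)|\la Al_0^{-d/2}+Al_0/H\lesssim A^{0.76}.
\]
So $\ip{\chi_z}{w}\ge H/5$. By the Cauchy--Schwarz inequality, the sum of $w(X_i)^2$ over the support of $\chi_z$ is $\gtrsim H^{d+2}$. Summing over these $x$,
\[
\epsilon^2\|w\|^2\gtrsim(H/A)^{d+2}A^{0.04(d-1)}=A^{0.03(d-2)} .
\]
This contradicts \eqref{norm} and proves the claim.

Choose $y$ with $\Prob(E_y)\to0$. Since $T_1^d/n\to0$, this remains true when the Poisson design is replaced by $N=n$ trials. Couple the reference model with the model \eqref{resc} as in Lemma \ref{lem:comp}. Note that $\eta\le H$ and $2H\le R_1$. By \eqref{layer} and \eqref{apriori}, w.o.p.
\[
\inf_{m\le-2H}\Lambda_0(m)\ge2\epsilon\int_{-2H}^{R_1}(\Gamma_t(0))_+\,dt\ge2\epsilon\int_{G(y)-H}^\infty(\Gamma^\star_t(y))_+\,dt .
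\]
By Lemma \ref{lem:level}(b), the last expression is the deviance, in the reference model, of some monotone $\Psi$ with $\Psi(y)\le G(y)-H$. Off $E_y$ it therefore exceeds $L^4$. Reflection gives the same bound for $m\ge2H$.

Hence $\mathcal I_n\subset[f_0(x_0)-2\epsilon H,\ f_0(x_0)+2\epsilon H]$ with probability tending to one. Since
\[
\epsilon H=\epsilon^{(d+0.02)/(d+2)}\asymp n^{-\frac1{d+2}-\frac1{50d(d+2)}},
\]
Theorem \ref{thm:short} follows.\qed

\end{document}
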